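\documentclass[10pt,a4paper,reqno]{amsart}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Dom}{\mathrm{Dom}}
\newcommand{\Ran}{\mathrm{Ran}}
\newcommand{\Ker}{\mathrm{Ker}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\J}{\mathscr J}
\newcommand{\tM}{\widetilde M}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}
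\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Free Laplacians and semicircular transport]{Free Laplacians, semicircular transport and spectral comparison: a free Caffarelli theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a comparison theorem for free Laplacians. Let $X=(X_1,\ldots,X_n)$ be a self-adjoint tuple with Lipschitz conjugate variables and free Poincar\'e constant $C_P$. Diez (2026) showed that the curvature condition $CD(c,\infty)$ with $c>0$ forces the free Laplacian $\Delta$ to have compact resolvent. Assuming only $c>-1/(3C_P)$, we construct a trace-preserving isomorphism from $W^*(X)$ onto the algebra of a semicircular $n$--tuple under which the two Dirichlet forms are equivalent. In particular, $\Delta$ has compact resolvent and $W^*(X)\cong L(\mathbb F_n)$. An example shows that compactness can fail without a curvature bound.

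For $c>0$ our constants are sharp. Every eigenvalue of $\Delta$ dominates the corresponding eigenvalue of the semicircular model of curvature $c$, and $X$ is a $c^{-1/2}$--Lipschitz image of a standard semicircular family. This proves the free version of E.~Milman's spectral comparison conjectured by Diez and, together with the isomorphism of the free group factors, his two isomorphism conjectures. Under $CD(0,\infty)$ we obtain a dimension-free bound of KLS type for the whole spectrum, and dimension-free ultracontractivity.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The classical comparison theorem and its free counterpart}

Let $\mu=e^{-V}dx$ be a probability measure on $\R^n$ with $\nabla^2V\geq c>0$. By Caffarelli's theorem~\cite{Caf}, $\mu$ is the image of the Gaussian measure of covariance $c^{-1}I_n$ under a contraction. Composition with this map preserves all $L^p$--norms and decreases the Dirichlet energy. E.~Milman~\cite{Mil} deduced that each eigenvalue of the Langevin generator of $\mu$ is at least the eigenvalue of the same rank of the Gaussian generator. Convexity thus does much more than make the spectrum discrete: it places the whole spectrum above an explicit model.
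\par\vspace{0.5em}
In free probability, the measure is replaced by a self-adjoint tuple $X=(X_1,\ldots,X_n)$ generating a tracial von Neumann algebra $M$. The gradient becomes Voiculescu's free difference quotient $\partial$, and the generator becomes the free Laplacian $\Delta=\partial^*\bar\partial$. The role of $\nabla^2V$ is played by the Jacobian $\J\xi$ of the conjugate variables, and the condition $CD(c,\infty)$ of Diez~\cite{DiezObata} asks that this Jacobian be bounded and satisfy $\J\xi\geq c$. The model is a standard semicircular family $S$. Its Laplacian is the number operator $\cL_n$, which has eigenvalue $k$ with multiplicity $n^k$.
\par\vspace{0.5em}
Jekel and Basa Landry~\cite{JL} pointed out that compactness of the resolvent and ultracontractivity were unknown for $\Delta$, even for Lipschitz conjugate variables. Diez~\cite[Theorem~3.1 and Corollary~3.3]{Diez} then proved compactness under $CD(c,\infty)$ with $c>0$, and bounded the eigenvalue counting function by
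\begin{equation}\label{catalan}
N_\Delta(t)\leq\sum_{k=0}^{\lfloor t/c\rfloor}\frac1{k+1}\binom{2k}{k}n^k .
\end{equation}
His argument lowers the spectral level by $c$ at each step, so it requires $c>0$. He conjectured that Milman's comparison holds in the free setting, which amounts to deleting the Catalan numbers from~\eqref{catalan}, and verified this for $n=1$ under a regularity assumption~\cite[Conjecture~3 and Proposition~5.16]{Diez}. For $c>0$ he also embedded $M$ into $L(\mathbb F_2)$, and conjectured that $M\cong L(\mathbb F_2)$ when $n\geq2$~\cite[Theorem~4.2, Conjectures~1 and~2]{Diez}.
\par\vspace{0.5em}
Isomorphisms with free group factors are known for several classes of free Gibbs laws. Guionnet and Shlyakhtenko~\cite{GS} treated small analytic perturbations of the quadratic potential; see also~\cite{JLS}. Dabrowski, Guionnet and Shlyakhtenko~\cite{DGS} treated smooth potentials which are strictly convex on an operator-norm ball in the sense of the extended Haagerup tensor product, under a further assumption on the interpolating laws. Jekel~\cite{Jek} treated limits of matrix models with uniformly convex and semi-concave potentials. All these constructions evaluate a potential away from the given tuple. The condition $CD(c,\infty)$ provides no potential, and it constrains a single derivative of $\xi$ at the single point $X$.

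\subsection{Free curvature and the rotation argument}

Our main result, Theorem~\ref{main}, shows that this information is enough, and that the curvature need not be positive. If $c>-1/(3C_P)$, where $C_P$ is the free Poincar\'e constant of $X$, there is a trace-preserving isomorphism $\alpha:M\to W^*(S)$ under which the Dirichlet forms $\cE_X$ and $\cE_S$ are equivalent. When $c\geq0$ we obtain
\begin{equation}\label{introcomp}
\max\Big\{c,\frac1{7C_P}\Big\}\,\cE_S(\alpha(f))\leq\cE_X(f)\leq\norm{\J\xi}\,\cE_S(\alpha(f)).
\end{equation}
Both inequalities are equalities for a semicircular family of variance $1/c$.
\par\vspace{0.5em}
The proof takes place in the free product $M*W^*(S)$. For $0\leq\theta\leq\pi/2$, let $E_\theta$ be the orthogonal projection onto the kernel of the closure of the derivation
\[
\delta_\theta=\cos\theta\,\partial^S-\sin\theta\,\partial^X .
\]
This kernel contains the coordinates of $\cos\theta\,X+\sin\theta\,S$, and it moves from $L^2(M)$ to $L^2(W^*(S))$. We apply the projections $E_\theta$ one after another along a fine partition. A step of length $h$ changes the energy by a factor at most $1+O(h)$, and loses only $O(h^2)$ of the squared $L^2$--norm. In the limit we get a unitary operator which is unital and completely positive together with its inverse, hence an isomorphism.
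\par\vspace{0.5em}
Both estimates come from an exact formula for the gradient of $E_\theta f$, which we derive from Dabrowski's almost-commutation identity~\cite{Dab14}. The formula involves the inverse of a Laplacian acting on tensors. For $c>0$ this operator is clearly invertible. For $c\leq0$ we use a feature of free probability with no classical analogue: a partial trace of the semicircular gradient is a bounded operator.
\par\vspace{0.5em}
Several ideas have earlier sources. The construction is a discrete, dual form of the heat-flow transport of Kim and Milman~\cite{KM}. Klartag and Putterman~\cite{KP} used conditional expectations along the classical heat flow to compare spectra, and Mikulincer and Shenfeld~\cite{MS} obtained Lipschitz bounds by treating short and long times separately, as we do for $c=0$. Our gradient formula is a free form of the Helffer--Sj\"ostrand representation~\cite{HS}. The fact that many closely spaced projections preserve the norm is the mechanism of the quantum Zeno effect. Andruchow and Larotonda~\cite{AL} showed that parallel transport along a smooth path of conditional expectations is multiplicative, under an $L^2$--bound on the derivative of the path; here energy estimates and compactness take the place of that bound. Finally, partial traces of the free gradient are already central in~\cite{Dab14} and in the proof of the free KLS bound in~\cite{Diez}.

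\subsection{Consequences and applications}

Section~\ref{operator} records the isomorphism $M\cong L(\mathbb F_n)$ and its application to polynomial free Gibbs laws. Combined with the isomorphism of the free group factors~\cite{OpenAI}, it settles Conjectures~1 and~2 of~\cite{Diez}.
\par\vspace{0.5em}
In Section~\ref{geometric} we deduce Conjecture~3 of~\cite{Diez}, together with a matching upper bound for the eigenvalues. For $c>0$ we then bound the Jacobian of $\alpha(X)$ by $c^{-1/2}$ in operator norm. This is a free Caffarelli theorem in several variables; for one variable see~\cite{DiezStein}. For $c=0$, we combine~\eqref{introcomp} with Diez's free KLS bound, and find that the covariance controls every eigenvalue, with a constant independent of its rank and of $n$. We end with ultracontractivity of the heat semigroup.

\section{Preliminaries}

\subsection{Free difference quotients, curvature and the semicircular model}

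Let $X=(X_1,\ldots,X_n)$, $1\leq n<\infty$, be an algebraically free tuple of bounded self-adjoint elements of a tracial $W^*$--probability space. We put
\[
M=W^*(X),\qquad M_0=\C\langle X\rangle,\qquad \cH_M=L^2(M)\bar\otimes L^2(M^{op}),
\]
and identify $L^2(M^{op})$ linearly with $L^2(M)$. The space $\cH_M$ carries the outer action $u(x\otimes y)v=ux\otimes yv$. It also carries the commuting right action $(x\otimes y)\sharp(u\otimes v)=xu\otimes vy$ of $M\bar\otimes M^{op}$. We abbreviate ``unital completely positive'' to u.c.p.

The free difference quotient $\partial=(\partial_1,\ldots,\partial_n):M_0\to\cH_M^n$ is the derivation for the outer action with $\partial_iX_j=\delta_{ij}1\otimes1$. Suppose that the conjugate variables $\xi_i=\partial_i^*(1\otimes1)$ exist. Then $(M_0\otimes M_0)^n\subset\Dom(\partial^*)$, so $\partial$ is closable~\cite{Voic}. We write $\bar\partial$ for its closure and set
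\[
\Delta=\partial^*\bar\partial,\qquad \cE_X(f)=\norm{\bar\partial f}_2^2,\qquad \Dom(\cE_X)=\Dom(\bar\partial)=\Dom(\Delta^{1/2}).
\]
The operators $e^{-t\Delta}$ restrict to normal trace-preserving u.c.p.\ maps of $M$~\cite{Sau,CS}. Voiculescu's free Poincar\'e inequality (see~\cite{Dab10}) states that
\[
\norm{f-\tau(f)}_2^2\leq C_P\,\cE_X(f),\qquad f\in\Dom(\cE_X),
\]
for some finite constant. We denote by $C_P=C_P(X)$ the best one and put $\lambda=1/C_P$.

For a positive self-adjoint operator $L$ on $L^2(M)$, let $L^\otimes$ be the closure of $L\otimes\id+\id\otimes L$, acting componentwise on direct sums of copies of $\cH_M$. Thus $e^{-tL^\otimes}=e^{-tL}\otimes e^{-tL}$, and the kernel of $L^\otimes$ in $\cH_M$ is $\Ker L\,\bar\otimes\,\Ker L$. The algebraic tensor square of a form core for $L$ is a form core for $L^\otimes$.

\begin{definition}[Dabrowski~\cite{Dab14}, Diez~\cite{DiezObata}]
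The tuple $X$ has \emph{Lipschitz conjugate variables} if each $\xi_i$ belongs to $\Dom(\bar\partial)$ and
\[
\J\xi:=(\bar\partial_j\xi_i)_{i,j=1}^n\in M_n(M\bar\otimes M^{op}).
\]
For $c\in\R$, it satisfies $CD(c,\infty)$ if moreover $\J\xi\geq c$ in this algebra.
\end{definition}

The matrix $\J\xi$ is always self-adjoint~\cite[Lemma~2.19]{DiezObata}. Viewing elements of $\cH_M^n$ as rows, let $\cR_X$ be right multiplication by $\J\xi$:
\[
(\cR_X\eta)_i=\sum_{j=1}^n\eta_j\sharp\bar\partial_i\xi_j .
\]
This operator is bounded and self-adjoint, and $CD(c,\infty)$ gives $c\leq\cR_X\leq\norm{\J\xi}$. The following identity is the main external input of our proof.

\begin{lemma}[{Dabrowski~\cite[Lemma~19(iii)]{Dab14}}]\label{dab}
Let $X$ have Lipschitz conjugate variables and let $f\in\Dom(\Delta^{3/2})$. Then $\bar\partial f\in\Dom(\Delta^\otimes)$ and
\[
\bar\partial\Delta f=(\Delta^\otimes+\cR_X)\bar\partial f .
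\]
\end{lemma}

Let $S=(S_1,\ldots,S_n)$ be a standard semicircular family, $N=W^*(S)\cong L(\mathbb F_n)$ and $N_0=\C\langle S\rangle$. We recall some standard facts~\cite{BS,Voic}. The conjugate variables of $S$ are the $S_i$ themselves, so $\cR_S=\id$. When $L^2(N)$ is identified with the full Fock space over $\C^n$, the free Laplacian of $S$ is the number operator $\cL_n$. Hence $C_P(S)=1$, and $\Dom(\cE_S)$ embeds compactly into $L^2(N)$. The maps $(\id\otimes\tau)\partial_i$ and $(\tau\otimes\id)\partial_i$ are the right and left annihilation operators, so that
\begin{equation}\label{annih}
\sum_{i=1}^n\norm{(\id\otimes\tau)\partial_ig}_2^2=\sum_{i=1}^n\norm{(\tau\otimes\id)\partial_ig}_2^2=\norm{g-\tau(g)}_2^2,\qquad g\in N_0 .
\end{equation}

\subsection{Reduced words in the free product}\label{words}

Let $X$ have Lipschitz conjugate variables. Put $\tM=M*N$ and $\tM_0=\C\langle X,S\rangle$, and let $E_M$, $E_N$ be the trace-preserving conditional expectations onto $M$ and $N$.

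By Gram--Schmidt, choose orthonormal linear bases $\mathsf B_X$ of $M_0\cap\Ker\tau$ and $\mathsf B_S$ of $N_0\cap\Ker\tau$. We call their elements $X$--letters and $S$--letters. A \emph{reduced word} is a product of letters of alternating types, the empty word being $1$. By freeness, the reduced words form an orthonormal linear basis of $\tM_0$. In particular $(X,S)$ is algebraically free.

Conjugate variables do not change when a free family is adjoined~\cite[Proposition~3.6]{Voic}. Therefore $(X,S)$ has Lipschitz conjugate variables $(\xi,S)$. We write $\nabla=(\partial^X,\partial^S)$ for its closed free difference quotient. Its curvature operator is
\[
\cR_{(X,S)}=\cR\oplus\id\quad\text{on }\cH_{\tM}^n\oplus\cH_{\tM}^n,
\]
where $\cR$ is right multiplication by $\J\xi$ on $\cH_{\tM}^n$. Under $CD(c,\infty)$ we still have $c\leq\cR\leq\norm{\J\xi}$.

Let $\mathsf U$ be the set of reduced words which do not end with an $X$--letter, and $\mathsf V$ the set of those which do not begin with one. Both contain the empty word. We have orthogonal decompositions into isometric copies of $L^2(M)$ and $\cH_M$:
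\begin{equation}\label{decomp}
L^2(\tM)=\bigoplus_{u\in\mathsf U}uL^2(M)=\bigoplus_{v\in\mathsf V}L^2(M)v,
\qquad
\cH_{\tM}=\bigoplus_{u\in\mathsf U,\,v\in\mathsf V}u\cH_Mv .
\end{equation}

\begin{lemma}\label{wordlemma}
Let $f\in\tM_0$, $x\in M_0$, $u\in\mathsf U$ and $v\in\mathsf V$. Then:
\begin{enumerate}
\item $\norm{\partial^Xf}_2^2\geq\lambda\norm{f-E_Nf}_2^2$ and $\norm{\partial^Sf}_2^2\geq\norm{f-E_Mf}_2^2$.
\item $E_Mf\in M_0$ and $\cE_X(E_Mf)\leq\norm{\partial^Xf}_2^2$. Likewise $E_Nf\in N_0$ and $\cE_S(E_Nf)\leq\norm{\partial^Sf}_2^2$.
\item $(\id\otimes E_M)\partial^X(ux)=u\,\partial x$ and $(E_M\otimes\id)\partial^X(xv)=(\partial x)v$.
\item $\norm{(\id\otimes E_M)\partial^Sf}_2\leq\norm f_2$ and $\norm{(E_M\otimes\id)\partial^Sf}_2\leq\norm f_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
In each item the two assertions are proved in the same way, and we treat the first. Expand $f=\sum_wf_ww$ in reduced words. For $u\in\mathsf U$ and $v\in\mathsf V$, put $f_{u,v}=\sum_{e\in\mathsf B_X}f_{uev}\,e$, a centered element of $M_0$. The Leibniz rule and~\eqref{decomp} give
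\begin{equation}\label{leibniz}
\partial^Xf=\sum_{u,v}u(\partial f_{u,v})v,\qquad\norm{\partial^Xf}_2^2=\sum_{u,v}\cE_X(f_{u,v}).
\end{equation}
The last sum is at least $\lambda\sum_{u,v}\norm{f_{u,v}}_2^2$, in which every word containing an $X$--letter is counted at least once. This proves (1). Item (2) follows from~\eqref{leibniz}, because $E_Mf=\tau(f)+f_{1,1}$.

For (3), write $\partial^X(ux)=(\partial^Xu)x+u\,\partial x$. The second legs of $(\partial^Xu)x$ lie in spaces $M_0wM_0$, where $w$ is a non-empty reduced word which begins and ends with an $S$--letter. These spaces are annihilated by $E_M$.

For (4), exchange the roles of $X$ and $S$ in~\eqref{leibniz}. This gives $\partial^Sf=\sum_{u',v'}u'(\partial g_{u',v'})v'$, where $u'$ does not end and $v'$ does not begin with an $S$--letter, and $g_{u',v'}=\sum_{e\in\mathsf B_S}f_{u'ev'}\,e$. For $y\in N_0$, the element $E_M(yv')$ equals $\tau(y)v'$ if $v'\in\{1\}\cup\mathsf B_X$, and vanishes otherwise. By orthogonality and~\eqref{annih},
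\[
\norm{(\id\otimes E_M)\partial^Sf}_2^2=\sum_{u'}\ \sum_{v'\in\{1\}\cup\mathsf B_X}\norm{g_{u',v'}}_2^2 .
\]
A word contributes to this sum only through its last $S$--letter, so the sum is at most $\norm f_2^2$.
\end{proof}

\section{Free curvature and comparison with the semicircular model}

We can now state the main theorem. A trace-preserving isomorphism and its unitary extension to $L^2$ are denoted by the same letter.

\begin{theorem}\label{main}
Let $X=(X_1,\ldots,X_n)$ satisfy $CD(c,\infty)$ for some
\[
c>-\frac1{3C_P(X)} .
\]
Then there are a trace-preserving $*$--isomorphism $\alpha:M\to N=W^*(S_1,\ldots,S_n)$ and constants $0<a\leq b<\infty$ such that $\alpha(\Dom(\cE_X))=\Dom(\cE_S)$ and
\begin{equation}\label{comparison}
a\,\cE_S(\alpha(f))\leq\cE_X(f)\leq b\,\cE_S(\alpha(f)),\qquad f\in\Dom(\cE_X).
\end{equation}
In particular, $\Delta$ has compact resolvent. If $c\geq0$, one can take
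\begin{equation}\label{constants}
a=\max\Big\{c,\frac1{7C_P(X)}\Big\},\qquad b=\norm{\J\xi}.
\end{equation}
\end{theorem}

\subsection{A free Helffer--Sj\"ostrand formula}

We first differentiate the projection onto the kernel of a partial gradient. Let $Z$ be a $d$--tuple with Lipschitz conjugate variables. Write $A=W^*(Z)$, let $\nabla$ be the closed free difference quotient of $Z$, and let $p\in M_d(\R)$ be an orthogonal projection, acting on $\cH_A^d$. The operator $p\nabla$ is closable, since its adjoint is defined on polynomial tensors. Let $L$ be the positive self-adjoint operator associated with the closure of the form $\norm{p\nabla f}_2^2$, $f\in\Dom(\nabla)$. The polynomials are a form core for $L$. Let $E$ be the orthogonal projection onto $\Ker L$, and let $\Pi=E\otimes E$, acting componentwise.

\begin{proposition}\label{HS}
The operators $e^{-tL}$ and $E$ restrict to normal trace-preserving u.c.p.\ maps of $A$. Suppose that the self-adjoint operator
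\[
K=L^\otimes+p\cR_Zp\qquad\text{on }p\cH_A^d
\]
satisfies $K\geq\gamma$ for some $\gamma>0$. Then for every $f\in\Dom(\nabla)$ we have $Ef\in\Dom(\nabla)$, and
\begin{align}
\nabla Ef&=\Pi(1-p)\big(\nabla f-\cR_ZK^{-1}p\nabla f\big),\label{HS1}\\
\norm{f-Ef}_2^2&=\ip{K^{-1}p\nabla f}{p\nabla f}.\label{HS2}
\end{align}
\end{proposition}

\begin{proof}
We approximate $L$ by full free Laplacians. For $0<\epsilon\leq1$ let $W=(p+\epsilon)^{1/2}\in M_d(\R)$. By the chain rule, the tuple $W^{-1}Z$ has closed free difference quotient $W\nabla$. Its conjugate variables are obtained by applying $W$ to those of $Z$. They are therefore Lipschitz, with curvature operator $W\cR_ZW$. The free Laplacian $L_\epsilon$ of this tuple is associated with the closed form
\[
\norm{p\nabla f}_2^2+\epsilon\norm{\nabla f}_2^2,\qquad f\in\Dom(\nabla).
\]
As $\epsilon\downarrow0$ these forms decrease to a closable form, whose closure defines $L$. By the monotone convergence theorem for forms~\cite[Theorem~VIII.3.11]{Kato}, $L_\epsilon\to L$ in the strong resolvent sense. Hence $e^{-tL_\epsilon}\to e^{-tL}$ strongly. Taking tensor squares, we see that $L_\epsilon^\otimes\to L^\otimes$ in the strong resolvent sense as well.

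Order intervals of $M_k(A)$ are closed in $L^2$, so a strong $L^2$--limit of trace-preserving u.c.p.\ maps is again such a map. It is normal because it preserves the trace. This applies to $e^{-tL}$, and then to $E=\lim_{t\to\infty}e^{-tL}$.

Let $f\in\Dom(\nabla)=\Dom(L_\epsilon^{1/2})$ and $s>0$. Then $(s+L_\epsilon)^{-1}f\in\Dom(L_\epsilon^{3/2})$. We apply Lemma~\ref{dab} to the tuple $W^{-1}Z$ and multiply by $W^{-1}$, which gives
\[
\big(s+L_\epsilon^\otimes+\cR_Z(p+\epsilon)\big)\nabla(s+L_\epsilon)^{-1}f=\nabla f .
\]
For $s>2\norm{\cR_Z}$, the operator in parentheses is inverted by a Neumann series which converges uniformly in $\epsilon$, and each term of the series converges strongly as $\epsilon\downarrow0$. Since $\nabla$ is closed, the vector $u_s=(s+L)^{-1}f$ belongs to $\Dom(\nabla)$ for such $s$, and
\[
\nabla u_s=(s+L^\otimes+\cR_Zp)^{-1}\nabla f .
\]
The operator $s+L^\otimes+\cR_Zp$ is triangular with respect to $p$ and $1-p$. Solving first for $p\nabla u_s$ and then for $(1-p)\nabla u_s$, we find $\nabla u_s=v_s$, where
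\[
v_s=(s+K)^{-1}p\nabla f+(s+L^\otimes)^{-1}(1-p)\big(\nabla f-\cR_Z(s+K)^{-1}p\nabla f\big).
\]
Now $s\mapsto(u_s,v_s)$ is real-analytic on $(0,\infty)$. For large $s$ it takes values in the graph of $\nabla$, which is a closed subspace. It therefore does so for all $s>0$.

As $s\downarrow0$ we have $su_s\to Ef$ and $s(s+L^\otimes)^{-1}\to\Pi$ strongly, while $(s+K)^{-1}\to K^{-1}$ in norm. Thus $sv_s$ converges to the right-hand side of~\eqref{HS1}, and closedness of $\nabla$ proves that identity. Finally,
\[
\ip{f-su_s}{f}=\ip{Lu_s}{f}=\ip{p\nabla u_s}{p\nabla f}=\ip{(s+K)^{-1}p\nabla f}{p\nabla f},
\]
and~\eqref{HS2} follows by letting $s\downarrow0$.
\end{proof}

\subsection{A uniform spectral gap along the rotation}

From now on $X$ satisfies the assumption of Theorem~\ref{main}, and $Z=(X,S)$ is as in Section~\ref{words}. For $\theta\in[0,\pi/2]$ we define, on $\Dom(\nabla)$,
\[
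\delta_\theta=\cos\theta\,\partial^S-\sin\theta\,\partial^X,\qquad D_\theta=\cos\theta\,\partial^X+\sin\theta\,\partial^S .
\]
Let $p_\theta$ be the projection onto the range of the isometry $\iota_\theta:\eta\mapsto(-\sin\theta\,\eta,\cos\theta\,\eta)$, so that $p_\theta\nabla=\iota_\theta\delta_\theta$. We denote by $L_\theta,E_\theta,\Pi_\theta,K_\theta$ the operators attached to $p_\theta$ above. Identifying the range of $p_\theta$ with $\cH_{\tM}^n$ through $\iota_\theta$, we have
\[
K_\theta=L_\theta^\otimes+\cos^2\theta+\sin^2\theta\,\cR .
\]
We also put $\cF_\theta=\{f\in\Dom(\nabla):\delta_\theta f=0\}$, and note that
\begin{equation}\label{onF}
\partial^Xf=\cos\theta\,D_\theta f,\qquad\partial^Sf=\sin\theta\,D_\theta f,\qquad f\in\cF_\theta .
\end{equation}

The two ends of the path are easy to identify. The derivation $\partial^S$ vanishes on $M_0$ and $\partial^X$ vanishes on $N_0$, so Lemma~\ref{wordlemma}(1) gives $\Ker L_0=L^2(M)$ and $\Ker L_{\pi/2}=L^2(N)$. By Lemma~\ref{wordlemma}(2), $E_M$ maps $\Dom(\nabla)$ into $\Dom(\cE_X)$ and $E_N$ maps it into $\Dom(\cE_S)$. Consequently
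\begin{equation}\label{ends}
E_0=E_M,\qquad E_{\pi/2}=E_N,\qquad\cF_0=\Dom(\cE_X),\qquad\cF_{\pi/2}=\Dom(\cE_S).
\end{equation}
On these two spaces, $D_0$ and $D_{\pi/2}$ are the closed free difference quotients of $X$ and $S$.

For $c>0$ it is clear that $K_\theta\geq\min\{1,c\}$. The next proposition gives a bound which persists without positive curvature.

\begin{proposition}\label{gap}
Let $\rho=\max\{-c,0\}$. For every $\theta\in[0,\pi/2]$,
\begin{equation}\label{gapbound}
K_\theta\geq\cos^2\theta+\big(\sqrt\lambda\sin\theta-\sqrt2\cos\theta\big)_+^2-\rho\sin^2\theta .
\end{equation}
In particular, there is $\gamma>0$ such that $K_\theta\geq\gamma$ for all $\theta$.
\end{proposition}

\begin{proof}
\emph{Step 1: The bound over $M$.} We claim that
\begin{equation}\label{oneforms}
\Delta^\otimes+\cR_X+\rho\geq\lambda\qquad\text{on }\cH_M^n .
\end{equation}
Put $\Box=\Delta^\otimes+\cR_X$ and $\mathcal G=\Ran(\bar\partial)$, which is closed by the Poincar\'e inequality. For $s>\norm{\cR_X}$ and $f\in\Dom(\bar\partial)$, Lemma~\ref{dab} gives
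\[
(s+\Box)^{-1}\bar\partial f=\bar\partial(s+\Delta)^{-1}f .
\]
Thus $\mathcal G$ reduces $\Box$. The right-hand side has norm $\norm{(s+\Delta)^{-1}\Delta^{1/2}f}_2\leq(s+\lambda)^{-1}\norm{\bar\partial f}_2$, so $\Box\geq\lambda$ on $\mathcal G$. The vectors $\bar\partial X_1,\ldots,\bar\partial X_n$ lie in $\mathcal G$ and span the kernel of $\Delta^\otimes$ in $\cH_M^n$. Hence $\ip{\Delta^\otimes\eta}{\eta}\geq\lambda\norm\eta_2^2$ for $\eta\in\mathcal G^\perp\cap\Dom(\Delta^\otimes)$. Since $\cR_X+\rho\geq0$, we get $\Box+\rho\geq\lambda$ on $\mathcal G^\perp$ too, which proves~\eqref{oneforms}.

\medskip\noindent\emph{Step 2: Conditioning the middle leg.} Let $\eta\in(\tM_0\otimes\tM_0)^n$; such vectors make up a form core for $K_\theta$. Put $P=\id\otimes E_M\otimes\id$ and consider the vectors
\begin{align*}
\Gamma_X\eta&=\big(P(\partial^X\otimes\id)\eta,\ P(\id\otimes\partial^X)\eta,\ (\cR+\rho)^{1/2}\eta\big),\\
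\Gamma_S\eta&=\big(P(\partial^S\otimes\id)\eta,\ P(\id\otimes\partial^S)\eta,\ 0\big)
\end{align*}
in the corresponding Hilbert direct sum. The quadratic form of $L_\theta^\otimes+\sin^2\theta\,(\cR+\rho)$ at $\eta$ is the left-hand side of the following inequality, which holds because $P$ is a contraction:
\begin{multline}\label{middle}
\norm{(\delta_\theta\otimes\id)\eta}_2^2+\norm{(\id\otimes\delta_\theta)\eta}_2^2+\sin^2\theta\,\norm{(\cR+\rho)^{1/2}\eta}_2^2\\
\geq\norm{\sin\theta\,\Gamma_X\eta-\cos\theta\,\Gamma_S\eta}_2^2 .
\end{multline}
Lemma~\ref{wordlemma}(4) gives $\norm{\Gamma_S\eta}_2\leq\sqrt2\norm\eta_2$. To estimate $\Gamma_X\eta$, write $\eta=\sum_{u,v}u\eta_{u,v}v$ according to~\eqref{decomp}, with $\eta_{u,v}\in(M_0\otimes M_0)^n$. We have $\cR(u\eta_{u,v}v)=u(\cR_X\eta_{u,v})v$. By Lemma~\ref{wordlemma}(3), orthogonality and~\eqref{oneforms},
\begin{align*}
\norm{\Gamma_X\eta}_2^2
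&=\sum_{u,v}\Big(\norm{(\partial\otimes\id)\eta_{u,v}}_2^2+\norm{(\id\otimes\partial)\eta_{u,v}}_2^2+\ip{(\cR_X+\rho)\eta_{u,v}}{\eta_{u,v}}\Big)\\
&\geq\lambda\norm\eta_2^2 .
\end{align*}
The triangle inequality now bounds the right-hand side of~\eqref{middle} from below by $(\sqrt\lambda\sin\theta-\sqrt2\cos\theta)_+^2\norm\eta_2^2$. This proves~\eqref{gapbound}.

\medskip\noindent\emph{Step 3: Uniformity.} Put $z=(\sqrt\lambda\sin\theta-\sqrt2\cos\theta)_+$. By Cauchy--Schwarz,
\[
\lambda\sin^2\theta\leq(z+\sqrt2\cos\theta)^2\leq3(z^2+\cos^2\theta).
\]
The right-hand side of~\eqref{gapbound} is therefore at least $(\lambda/3-\rho)\sin^2\theta$, and $\rho<\lambda/3$ by assumption. It is also continuous in $\theta$ and equal to $1$ at $\theta=0$. Its minimum on $[0,\pi/2]$ is thus positive.
\end{proof}

\subsection{The effect of one projection}

Write $C=\norm{\J\xi}$ and $\kappa=(1+C)/\gamma$. For $\beta\geq0$ set
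\[
Q_\beta(f)=\norm{\partial^Xf}_2^2+\beta\norm{\partial^Sf}_2^2,\qquad w_\beta(\theta)=\cos^2\theta+\beta\sin^2\theta .
\]
By~\eqref{onF}, $Q_\beta(f)=w_\beta(\theta)\norm{D_\theta f}_2^2$ for $f\in\cF_\theta$.

\begin{lemma}\label{step}
Let $\varphi,\theta\in[0,\pi/2]$ and $f\in\cF_\varphi$. Then $E_\theta f\in\cF_\theta$, and
\begin{equation}\label{crude}
\begin{aligned}
\norm{f-E_\theta f}_2^2&\leq\gamma^{-1}\abs{\theta-\varphi}^2\norm{D_\varphi f}_2^2,\\
\norm{D_\theta E_\theta f}_2&\leq(1+\kappa\abs{\theta-\varphi})\norm{D_\varphi f}_2 .
\end{aligned}
\end{equation}
If $c\geq0$, we have in addition:
\begin{enumerate}
\item if $\varphi\leq\theta$, $\beta\geq0$ and $K_\theta\geq w_\beta(\theta)$, then $Q_\beta(E_\theta f)\leq Q_\beta(f)$;
\item if $\varphi\geq\theta$, then $Q_C(E_\theta f)\leq Q_C(f)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eta=D_\varphi f$. By~\eqref{onF}, $\delta_\theta f=-\sin(\theta-\varphi)\eta$ and $D_\theta f=\cos(\theta-\varphi)\eta$. Proposition~\ref{gap} allows us to apply Proposition~\ref{HS}. Hence $E_\theta f\in\cF_\theta$, and~\eqref{HS2} gives the first inequality in~\eqref{crude}. The component of $(\cR\oplus\id)\iota_\theta\zeta$ in the direction $(\cos\theta,\sin\theta)$ is $\sin\theta\cos\theta\,(1-\cR)\zeta$. Thus~\eqref{HS1} reads
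\begin{equation}\label{stepformula}
D_\theta E_\theta f=\Pi_\theta\Big(\cos(\theta-\varphi)+\sin(\theta-\varphi)\sin\theta\cos\theta\,(1-\cR)K_\theta^{-1}\Big)\eta ,
\end{equation}
and the second inequality in~\eqref{crude} follows.

Assume now $c\geq0$. If $\theta\in\{0,\pi/2\}$, then~\eqref{stepformula} reduces to $D_\theta E_\theta f=\cos(\theta-\varphi)\Pi_\theta\eta$. For these two values of $\theta$ and every $\beta\geq0$ we have $w_\beta(\theta)\cos^2(\theta-\varphi)\leq w_\beta(\varphi)$, which gives (1) and (2).

Let $0<\theta<\pi/2$, and put
\[
G=\cos^2\theta\,K_\theta^{-1},\qquad r=\frac{\cos\varphi}{\cos\theta},\qquad q=\frac{\sin\varphi}{\sin\theta}.
\]
Since $K_\theta\geq\cos^2\theta$, we have $0\leq G\leq1$. The relation $\Pi_\theta L_\theta^\otimes=0$ gives
\[
\sin^2\theta\,\Pi_\theta(1-\cR)K_\theta^{-1}=\Pi_\theta(K_\theta^{-1}-1).
\]
Moreover, $\cos(\theta-\varphi)-\sin(\theta-\varphi)\cot\theta=q$ and $\sin(\theta-\varphi)=(r-q)\sin\theta\cos\theta$. Substituting in~\eqref{stepformula}, we obtain
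\begin{equation}\label{convex}
D_\theta E_\theta f=\Pi_\theta B\eta,\qquad B=rG+q(1-G).
\end{equation}
By convexity of the square and functional calculus, $B^2\leq q^2+(r^2-q^2)G$. It suffices to check that
\begin{equation}\label{compress}
(r^2-q^2)\,\Pi_\theta G\Pi_\theta\leq(r^2-q^2)\frac{\cos^2\theta}{w_\beta(\theta)}\,\Pi_\theta ,
\end{equation}
with $\beta=C$ in case (2). Indeed, we then get
\[
\norm{\Pi_\theta B}^2=\norm{\Pi_\theta B^2\Pi_\theta}\leq q^2+(r^2-q^2)\frac{\cos^2\theta}{w_\beta(\theta)}=\frac{w_\beta(\varphi)}{w_\beta(\theta)},
\]
which gives $Q_\beta(E_\theta f)\leq Q_\beta(f)$.

In case (1) we have $r\geq q\geq0$ and $G\leq\cos^2\theta/w_\beta(\theta)$, so~\eqref{compress} holds. In case (2) we have $0\leq r\leq q$. A unit vector $\zeta$ in the range of $\Pi_\theta$ satisfies $L_\theta^\otimes\zeta=0$, so Cauchy--Schwarz gives
\[
1\leq\ip{K_\theta\zeta}{\zeta}\ip{K_\theta^{-1}\zeta}{\zeta}\leq w_C(\theta)\ip{K_\theta^{-1}\zeta}{\zeta}.
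\]
Thus $\Pi_\theta G\Pi_\theta\geq\cos^2\theta\,w_C(\theta)^{-1}\Pi_\theta$, and~\eqref{compress} holds again.
\end{proof}

\subsection{Construction of the isomorphism}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\theta_*=\arctan\sqrt{2/\lambda}$. For a partition $0=\theta_0<\cdots<\theta_m=\pi/2$ containing $\theta_*$, with mesh $h$, we set
\[
\Phi=E_{\theta_m}\cdots E_{\theta_1}E_{\theta_0}.
\]
By~\eqref{ends}, $\Phi$ can be viewed as a contraction from $L^2(M)$ to $L^2(N)$, and its adjoint is the same product in reverse order. By Proposition~\ref{HS}, these two operators restrict to trace-preserving u.c.p.\ maps $M\to N$ and $N\to M$. The argument has five steps.

\medskip\noindent\emph{Step 1: The products are almost isometric.}
Let $f\in\Dom(\cE_X)$, $f_0=f$ and $f_j=E_{\theta_j}f_{j-1}$. By Lemma~\ref{step}, $f_j\in\cF_{\theta_j}$ and $\norm{D_{\theta_j}f_j}_2^2\leq e^{\kappa\pi}\cE_X(f)$ for all $j$. Pythagoras' theorem gives $\norm f_2^2-\norm{\Phi f}_2^2=\sum_j\norm{f_{j-1}-f_j}_2^2$. Hence, by~\eqref{crude},
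\begin{equation}\label{forward}
\cE_S(\Phi f)\leq e^{\kappa\pi}\cE_X(f),\qquad0\leq\norm f_2^2-\norm{\Phi f}_2^2\leq\frac{\pi e^{\kappa\pi}}{2\gamma}\,h\,\cE_X(f).
\end{equation}
Running through the partition backwards, we obtain for $g\in\Dom(\cE_S)$
\begin{equation}\label{backward}
\cE_X(\Phi^*g)\leq e^{\kappa\pi}\cE_S(g),\qquad0\leq\norm g_2^2-\norm{\Phi^*g}_2^2\leq\frac{\pi e^{\kappa\pi}}{2\gamma}\,h\,\cE_S(g).
\end{equation}

\medskip\noindent\emph{Step 2: Passage to the limit.}
The Hilbert spaces are separable, so we can choose partitions with mesh tending to zero whose products $\Phi_\ell$ converge in the weak operator topology to a contraction $U:L^2(M)\to L^2(N)$. Then $\Phi_\ell^*\to U^*$ in the same topology.

Let $f\in\Dom(\cE_X)$. By~\eqref{forward}, the sequence $\Phi_\ell f$ is bounded in $\Dom(\cE_S)$, which embeds compactly into $L^2(N)$. Thus $\Phi_\ell f\to Uf$ in norm, and $\norm{Uf}_2=\norm f_2$. By density, $U$ is an isometry and $\Phi_\ell\to U$ strongly. Closed forms are lower semicontinuous, so $Uf\in\Dom(\cE_S)$ and
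\begin{equation}\label{lsc1}
\cE_S(Uf)\leq\liminf_\ell\cE_S(\Phi_\ell f)\leq e^{\kappa\pi}\cE_X(f).
\end{equation}
The isometry $U$ therefore sends the unit ball of $\Dom(\cE_X)$ onto a relatively compact set. That ball is then itself relatively compact in $L^2(M)$, which means that $\Delta$ has compact resolvent.

We can now repeat the argument with~\eqref{backward}. It shows that $\Phi_\ell^*\to U^*$ strongly, that $U^*$ is an isometry, and that for $g\in\Dom(\cE_S)$ we have $U^*g\in\Dom(\cE_X)$ and
\begin{equation}\label{lsc2}
\cE_X(U^*g)\leq\liminf_\ell\cE_X(\Phi_\ell^*g)\leq e^{\kappa\pi}\cE_S(g).
\end{equation}
Hence $U$ is unitary, it maps $\Dom(\cE_X)$ onto $\Dom(\cE_S)$, and it satisfies~\eqref{comparison} with $a^{-1}=b=e^{\kappa\pi}$.

\medskip\noindent\emph{Step 3: Multiplicativity.}
As strong limits, $U$ and $U^*$ restrict to trace-preserving u.c.p.\ maps $\alpha:M\to N$ and $\alpha':N\to M$. These maps are inverse to each other. For $x\in M$, two applications of the Kadison--Schwarz inequality give
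\[
x^*x=\alpha'(\alpha(x^*x))\geq\alpha'(\alpha(x)^*\alpha(x))\geq x^*x .
\]
Since $\alpha'$ is injective, $\alpha(x^*x)=\alpha(x)^*\alpha(x)$. By polarization, $\alpha$ is a $*$--isomorphism. This proves the first part of the theorem. We assume from now on that $c\geq0$.

\medskip\noindent\emph{Step 4: The sharp constants.}
We have $K_\theta\geq w_c(\theta)$ for every $\theta$. Lemma~\ref{step}(1), applied at each step, gives
\[
c\,\cE_S(\Phi f)=Q_c(f_m)\leq Q_c(f_0)=\cE_X(f).
\]
In the same way, Lemma~\ref{step}(2) gives
\[
\cE_X(\Phi^*g)=Q_C(\Phi^*g)\leq Q_C(g)=C\,\cE_S(g).
\]
By~\eqref{lsc1} and~\eqref{lsc2}, the inequalities~\eqref{comparison} hold with $c$ and $C$ in place of $a$ and $b$.

\medskip\noindent\emph{Step 5: The bound by the Poincar\'e constant.}
Let $k$ be the index with $\theta_k=\theta_*$. In the first $k$ steps we use Lemma~\ref{step}(1) with $\beta=0$. Together with~\eqref{onF}, this yields
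\[
\norm{\partial^Sf_k}_2^2=\tan^2\theta_*\,\norm{\partial^Xf_k}_2^2\leq\frac2\lambda\,\cE_X(f).
\]
For $j\geq k$ put $t_j=\lambda^{-1/2}\cot\theta_j$, so that $t_j$ decreases from $1/\sqrt2$ to $0$. By~\eqref{onF}, $Q_\beta(f_j)=(\lambda t_j^2+\beta)\norm{\partial^Sf_j}_2^2$ for every $\beta\geq0$. For $j>k$, the bound~\eqref{gapbound} says that $K_{\theta_j}\geq w_{\beta_j}(\theta_j)$ with $\beta_j=\lambda(1-\sqrt2\,t_j)^2$. Lemma~\ref{step}(1) therefore gives
\[
\norm{\partial^Sf_j}_2^2\leq\Big(1+\frac{t_{j-1}^2-t_j^2}{t_j^2+(1-\sqrt2\,t_j)^2}\Big)\norm{\partial^Sf_{j-1}}_2^2 .
\]
We multiply these inequalities and use $1+x\leq e^x$. As the mesh tends to zero, the sum in the exponent converges to
\begin{align*}
\int_0^{1/\sqrt2}\frac{2t\,dt}{3t^2-2\sqrt2\,t+1}
&=\Big[\tfrac13\log(3t^2-2\sqrt2\,t+1)+\tfrac{2\sqrt2}3\arctan(3t-\sqrt2)\Big]_0^{1/\sqrt2}\\
&=\frac{\sqrt2\,\pi-\log2}3 .
\end{align*}
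By~\eqref{lsc1},
\[
\cE_S(\alpha(f))\leq2^{2/3}e^{\sqrt2\pi/3}\,C_P\,\cE_X(f).
\]
Since $2^{2/3}e^{\sqrt2\pi/3}=6.98\ldots<7$, this completes the proof of~\eqref{constants}.
\end{proof}

Some restriction on the curvature is necessary. The following example answers negatively the compactness question of~\cite{JL} for general Lipschitz conjugate variables.

\begin{example}[The critical quartic law]\label{critical}
Let $\sigma$ be the standard semicircle law, and let $X_1$ have law $d\mu(x)=x^2d\sigma(x)$. On $[-2,2]$ we have $2\,\mathrm{p.v.}\!\int(x-y)^{-1}d\sigma(y)=x$. Since $y^2/(x-y)=x^2/(x-y)-x-y$, the conjugate variable of $X_1$ is $X_1^3-2X_1$. Its difference quotient is $x^2+xy+y^2-2$, so $X_1$ satisfies $CD(-2,\infty)$.

Fix a non-zero smooth function $\psi$ supported in $[-1,1]$, and let $f_\epsilon(x)=\epsilon^{-3/2}\psi(x/\epsilon)$. Then $\norm{f_\epsilon}_2^2\to\pi^{-1}\int x^2\abs{\psi(x)}^2dx>0$, and $f_\epsilon\to0$ weakly in $L^2(\mu)$. Polynomial approximation in $C^1$ shows that $f_\epsilon\in\Dom(\cE_{X_1})$, with
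\[
\cE_{X_1}(f_\epsilon)=\iint\Big|\frac{f_\epsilon(x)-f_\epsilon(y)}{x-y}\Big|^2x^2y^2\,d\sigma(x)\,d\sigma(y).
\]
The square $[-2\epsilon,2\epsilon]^2$ contributes $O(\epsilon^{-5}\epsilon^6)$. Outside it, the integrand vanishes unless, up to symmetry, $\abs x\leq\epsilon$ and $\abs y>2\epsilon$. In that region $y^2\leq4(x-y)^2$. Hence $\cE_{X_1}(f_\epsilon)\leq8\norm{f_\epsilon}_2^2+O(\epsilon)$, and the free Laplacian does not have compact resolvent. Adjoining free semicircular variables and using the same functions gives an example for every $n$.
\end{example}

\section{Operator-algebraic consequences}\label{operator}

Theorem~\ref{main} upgrades the embedding of~\cite[Theorem~4.2]{Diez} to an isomorphism, under a weaker assumption.

\begin{corollary}[Isomorphism with a free group factor]\label{iso}
If $X=(X_1,\ldots,X_n)$ satisfies $CD(c,\infty)$ with $c>-1/(3C_P(X))$, and in particular if it satisfies $CD(0,\infty)$, then $W^*(X_1,\ldots,X_n)\cong L(\mathbb F_n)$ as tracial von Neumann algebras.
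\end{corollary}

According to~\cite{OpenAI}, $L(\mathbb F_n)\cong L(\mathbb F_2)$ for every $n\geq2$. With this result, which is used nowhere in our proofs, Corollary~\ref{iso} gives $W^*(X)\cong L(\mathbb F_2)$ whenever $n\geq2$ and $c>0$. This is Conjecture~2 of~\cite{Diez}, and Conjecture~1 is its special case $C_P(X)=1/c$.

For free Gibbs laws, the Hessian has to be examined only at the realized tuple. We write $\mathscr DV$ for the cyclic gradient of a non-commutative polynomial $V$.

\begin{corollary}[Polynomial Gibbs laws]
Let $V=V^*$ be a non-commutative polynomial, and let $X$ be a bounded self-adjoint $n$--tuple with conjugate variables $\mathscr DV(X)$. Suppose that $\J\mathscr DV(X)\geq0$ in $M_n(M\bar\otimes M^{op})$. Then $W^*(X)\cong L(\mathbb F_n)$, and the free Laplacian of $X$ has compact resolvent.
\end{corollary}

\begin{proof}
Polynomial conjugate variables are Lipschitz, so $X$ satisfies $CD(0,\infty)$.
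\end{proof}

\section{Some geometric consequences}\label{geometric}

\subsection{The free version of E.~Milman's spectral comparison}

For a positive operator $L$ with compact resolvent, let $\lambda_0(L)\leq\lambda_1(L)\leq\cdots$ be its eigenvalues, listed with multiplicity. Let $N_L(t)$ be the number of those which do not exceed $t$.

\begin{theorem}[Free spectral comparison]\label{milman}
Let $X$, $a$ and $b$ be as in Theorem~\ref{main}. Then
\[
a\,\lambda_k(\cL_n)\leq\lambda_k(\Delta)\leq b\,\lambda_k(\cL_n),\qquad k\geq0 .
\]
In particular, under $CD(c,\infty)$ with $c>0$ we have $\lambda_k(\Delta)\geq\lambda_k(c\cL_n)$ for all $k$, and
\[
\sum_{k=0}^{\lfloor t/\norm{\J\xi}\rfloor}n^k\leq N_\Delta(t)\leq\sum_{k=0}^{\lfloor t/c\rfloor}n^k,\qquad t\geq0 .
\]
In this case we also have $\Tr(e^{-t\Delta})\leq(1-ne^{-ct})^{-1}$ for $t>(\log n)/c$.
\end{theorem}

\begin{proof}
The unitary $\alpha$ maps the $(k+1)$--dimensional subspaces of $\Dom(\cE_X)$ bijectively onto those of $\Dom(\cE_S)$. The first assertion thus follows from~\eqref{comparison} and the min--max principle. The others follow from~\eqref{constants} and the description of the spectrum of $\cL_n$.
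\end{proof}

This proves Conjecture~3 of~\cite{Diez}. All the bounds stated for $c>0$ are equalities for a semicircular family of variance $1/c$.

\subsection{A free Caffarelli contraction theorem}

Under positive curvature, the same isomorphism also satisfies an estimate in operator norm.

\begin{theorem}[Free Caffarelli theorem]\label{caffarelli}
Let $X$ satisfy $CD(c,\infty)$ with $c>0$. There is a self-adjoint tuple $T=(T_1,\ldots,T_n)$ in $N\cap\Dom(\cE_S)$ which has the same law as $X$, generates $N$, and satisfies
\[
\big\|(\partial^S_jT_i)_{i,j=1}^n\big\|_{M_n(N\bar\otimes N^{op})}\leq\frac1{\sqrt c}.
\]
\end{theorem}

\begin{proof}
We take $T_i=\alpha(X_i)$, so that only the norm bound remains to be proved. Put $\mathcal A=M_n(\tM\bar\otimes\tM^{op})$, and let operators on $\cH_{\tM}^n$ act on matrices row by row. The norm balls of $\mathcal A$ are convex and closed in $L^2$.

The operators $e^{-tL_\theta^\otimes}$ and $\Pi_\theta$ act entrywise by tensor squares of normal u.c.p.\ maps, so they are contractions of $\mathcal A$. The operator $e^{-t\cR}$ acts by right multiplication by $e^{-t\J\xi}$, so its norm on $\mathcal A$ is at most $e^{-ct}$. By the Trotter product formula, $e^{-tK_\theta}$ has norm at most $e^{-tw_c(\theta)}$ on $\mathcal A$. Integrating in $t$, we see that $K_\theta^{-1}$ has norm at most $1/w_c(\theta)$ on $\mathcal A$.

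Fix a partition, and let $H_j$ be the matrix whose $i$--th row is $D_{\theta_j}E_{\theta_j}\cdots E_{\theta_0}X_i$. Then $H_0$ is the identity matrix. Consider the step from $\varphi=\theta_{j-1}$ to $\theta=\theta_j<\pi/2$. In~\eqref{convex} we have $B=q+(r-q)G$ with $r\geq q\geq0$. Hence $\Pi_\theta B$ has norm on $\mathcal A$ at most
\[
q+(r-q)\frac{\cos^2\theta}{w_c(\theta)}=\frac{\cos\theta\cos\varphi+c\sin\theta\sin\varphi}{w_c(\theta)}\leq\Big(\frac{w_c(\varphi)}{w_c(\theta)}\Big)^{1/2},
\]
by Cauchy--Schwarz. For $\theta=\pi/2$, formula~\eqref{stepformula} gives the factor $\sin\varphi$, which obeys the same bound. The product of these bounds telescopes, and $\norm{H_m}_{\mathcal A}\leq c^{-1/2}$.

The rows of $H_m$ are the vectors $\partial^S\Phi X_i$. Along the sequence $\Phi_\ell$ these vectors are bounded in $L^2$, and $\Phi_\ell X_i\to T_i$. By closedness they converge weakly to $\partial^ST_i$. The norm bound passes to this weak limit.
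\end{proof}

\subsection{A free KLS bound for the whole spectrum}

Let $\Cov(X)$ be the covariance matrix of $X$. Diez~\cite[Theorem~5.12]{Diez} proved that $CD(0,\infty)$ implies
\begin{equation}\label{KLS}
C_P(X)\leq10\,\norm{\Cov(X)}_{\mathrm{op}} .
\end{equation}
This controls the bottom of the positive spectrum. Our comparison propagates it to all eigenvalues, at the cost of a universal factor.

\begin{corollary}\label{allKLS}
If $X$ satisfies $CD(0,\infty)$, then $\Delta$ has compact resolvent and
\[
\lambda_k(\Delta)\geq\frac{\lambda_1(\Delta)}7\,\lambda_k(\cL_n)\geq\frac{\lambda_k(\cL_n)}{70\,\norm{\Cov(X)}_{\mathrm{op}}},\qquad k\geq0 .
\]
\end{corollary}

\begin{proof}
Apply Theorem~\ref{milman} with $a=1/(7C_P)=\lambda_1(\Delta)/7$, and then~\eqref{KLS}.
\end{proof}

This statement has no classical counterpart. The two-sided exponential law is log-concave, but its Langevin generator has essential spectrum.

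\subsection{Ultracontractivity}

It is remarked in~\cite[Section~1.1]{Diez} that a comparison of Dirichlet forms with the semicircular one entails ultracontractivity. We make this quantitative by Nash's method~\cite{Nash}.

\begin{corollary}\label{ultra}
Let $X$ and $a$ be as in Theorem~\ref{main}. For every $t>0$, $e^{-t\Delta}$ maps $L^2(M)$ into $M$, and
\[
\norm{e^{-t\Delta}f}\leq\max\big\{\sqrt2,\ 21\,(at)^{-3/2}\big\}\norm f_2 .
\]
In particular, all eigenfunctions of $\Delta$ are bounded. Under $CD(0,\infty)$ the estimate holds with $a=(70\norm{\Cov(X)}_{\mathrm{op}})^{-1}$, whatever the value of $n$.
\end{corollary}

\begin{proof}
We use the Haagerup--Bo\.zejko inequality $\norm g\leq(j+1)\norm g_2$ for $g\in\Ker(\cL_n-j)$; see~\cite{Boz,BS}. For an integer $k\geq1$, it shows that the spectral projection of $\cL_n$ for $[0,k)$ has norm at most $k^{3/2}$ from $L^2(N)$ to $N$. By duality the same bound holds from $L^1(N)$ to $L^2(N)$. Hence $\norm g_2^2\leq k^3\norm g_1^2+\cE_S(g)/k$. Since $\alpha$ preserves the $L^1$-- and $L^2$--norms,~\eqref{comparison} gives
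\[
\norm f_2^2\leq k^3\norm f_1^2+\frac1{ak}\cE_X(f),\qquad f\in\Dom(\cE_X).
\]
Let $f\in L^2(M)$ with $\norm f_1\leq1$, and put $y(t)=\norm{e^{-t\Delta}f}_2^2$. The semigroup contracts $L^1$, so $y'\leq-2ak(y-k^3)$ for every $k\geq1$. As long as $y\geq2$, we take $k=\lfloor(y/2)^{1/3}\rfloor\geq\frac12(y/2)^{1/3}$ and get $y'\leq-2^{-4/3}a\,y^{4/3}$. Since $y$ is non-increasing, integration gives $y(t)\leq\max\{2,432(at)^{-3}\}$. This bounds $e^{-t\Delta}$ from $L^1$ to $L^2$, and duality gives the stated estimate. The last assertion follows from~\eqref{constants} and~\eqref{KLS}.
\end{proof}

\subsection{Further questions}

Example~\ref{critical} shows that the number $1/3$ in the hypothesis of Theorem~\ref{main} cannot be made arbitrarily large. We do not know its best value, nor the best value of the constant $7$ in~\eqref{constants}. Our isomorphism is obtained by compactness, and we have not shown that it is independent of the chosen partitions. We also do not know whether it maps $C^*(X)$ onto $C^*(S)$, as the perturbative transport maps of~\cite{GS,JLS} do.

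\end{document}
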